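# Windows for separated quotients: tilting bundles and non-projective flops

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a representation $V$ of a connected reductive group $G$ we attach a zonotope, and hence finitely many tautological bundles on $[V/G]$. We show that the category they generate localizes onto the derived category of an open substack exactly when that substack is separated. No stability condition and no symmetry of $V$ is needed. Consequently, one finite complex resolves the diagonal of every separated quotient, and all proper quotients are semiorthogonal components of one category with a tilting object. For quasi-symmetric representations, and for smooth stacks locally modelled on them, we deduce that a Deligne–Mumford GIT quotient is derived equivalent to every proper quotient, projective or not. This includes crepant resolutions that no sequence of elementary toric flops connects.

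## 1. Introduction

The derived category of a quotient is often controlled by a few tautological bundles. Kapranov [Kap] showed this for Grassmannians, and Donovan and Segal [DS] showed that the same bundles control both sides of a Grassmannian flop. For derived Grassmannians of a perfect complex $\mathcal E$ of rank $r\ge0$, Jiang and Zong [JZ] identify $\operatorname{Perf}(\operatorname{Gr}(\mathcal E^\vee[1],d-r))$ with the vacuum component of $\operatorname{Perf}(\operatorname{Gr}(\mathcal E,d))$. In rank zero the two categories are equivalent, in line with the conjecture of Bondal–Orlov and Kawamata on flops [BO, Kaw].

For the tautological complex, these two Grassmannians are open substacks of a single linear quotient stack. This suggests a question for any representation of a reductive group. Is there one finite set of bundles that governs all of its quotients, and which quotients does it govern?

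Window theory [HL1, BFK] treats one GIT quotient at a time, through its Kempf–Ness stratification. Many proper quotients do not come from a linearization, and then no such stratification is available. We show that separatedness alone is enough.

### 1.1. Main results

Let $G$ be a connected reductive group with weight lattice $M$ and Weyl group $W$. Let $V$ be a representation with weights $\beta_1,\dots,\beta_n$, and put $R=k[V]^G$.

For each line $\ell\subset M_{\mathbb R}$ containing a nonzero weight, add up the weights on each of its two rays. Let $b_\ell$ be the longer of the two sums, or either one if their lengths agree. For $\delta\in M_{\mathbb R}^W$, put
$$
\nabla=\sum_\ell\left[-\tfrac12,\tfrac12\right]b_\ell,\qquad \Pi=\delta+\nabla,\qquad \mathcal L=\{\chi\text{ dominant}:\chi+\rho\in\Pi\}.
$$
Write $V_\chi$ for the irreducible representation of highest weight $\chi$, and set
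$$
\mathcal V_\chi=V_\chi\otimes\mathcal O_V,\qquad \mathcal T=\bigoplus_{\chi\in\mathcal L}\mathcal V_\chi,\qquad \Lambda=\operatorname{End}(\mathcal T).
$$
The *window* $\mathcal W\subset D^b([V/G])$ is the thick subcategory generated by $\mathcal T$.

The minimal bimodule resolution of $\Lambda$ yields a finite complex $\mathcal P_\bullet$ on $[V/G]\times[V/G]$, whose terms are sums of the bundles $\mathcal V_\chi^\vee\boxtimes\mathcal V_\mu$ with $\chi,\mu\in\mathcal L$. It comes with a map to $\Delta_*\mathcal O$.

**Theorem A** (Theorem 3.2). *For a $G$-stable open subset $U\subset V$, the following are equivalent.*

1. *The stack $[U/G]$ is separated, that is, $G$ acts properly on $U$.*
2. *There is a semiorthogonal decomposition $D^b([V/G])=\langle\mathcal A,\mathcal W,\mathcal B\rangle$ in which $\mathcal A$ and $\mathcal B$ restrict to zero on $U$.*
3. *Restriction $\mathcal W\to D^b([U/G])$ is a Verdier localization.*
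4. *The complex $\mathcal P_\bullet$ restricts to a resolution of the diagonal of $[U/G]$.*

A *proper quotient* is a nonempty open substack $[U/G]$ that is proper over $\operatorname{Spec}R$. Every nonempty GIT quotient with finite stabilizers is an example.

**Theorem B** (Proposition 2.4 and Theorem 3.3). *The algebra $\Lambda$ has finite global dimension, and $\mathcal W\simeq D^b(\operatorname{mod}\Lambda)$. The derived category of every proper quotient is a semiorthogonal component of $\mathcal W$. If a central cocharacter acts on $V$ with positive weights, the bundles $\mathcal V_\chi$, $\chi\in\mathcal L$, form a full strong exceptional collection in $\mathcal W$.*

The representation $V$ is *quasi-symmetric* if its weights on each line sum to zero. For a character $\theta$, write $X_\theta=[V^{ss}(\theta)/G]$. We call $\theta$ *dominating* if, for each Kempf–Ness cocharacter $\lambda$ and each line $\ell\not\subset\lambda^\perp$, the sum of the weights on the $\lambda$-negative ray is at least as long as the sum on the other ray. For quasi-symmetric $V$, every character is dominating.

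**Theorem C** (Theorem 4.2). *Suppose that $X_\theta$ is nonempty with finite stabilizers, and take $\delta=\varepsilon\theta$ with $\varepsilon$ irrational.*

1. *If $\theta$ is dominating, then $\mathcal T$ is a tilting bundle on $X_\theta$, and the derived category of every proper quotient embeds fully faithfully in $D^b(X_\theta)$.*
2. *If $V$ is quasi-symmetric, then $\mathcal T$ is a tilting bundle on every proper quotient, with endomorphism algebra $\Lambda$. In particular, all proper quotients are derived equivalent.*

The second part globalizes as follows.

**Theorem D** (Theorem 4.4). *Let $\mathfrak X$ be a connected smooth stack of finite type with affine diagonal and a good moduli space $Y$. Assume that the normal space at each closed point is quasi-symmetric for the identity component of the stabilizer. Let $\theta$ be a line bundle whose semistable locus $X_\theta$ over $Y$ is nonempty with finite stabilizers. Then every nonempty open substack $\mathcal U\subset\mathfrak X$ that is proper over $Y$ satisfies*
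$$
D^b(\mathcal U)\simeq D^b(X_\theta).
$$

In Section 5 we apply these results to the Lawrence and hypertoric stacks of arbitrary fine zonotopal tilings. Their derived categories do not depend on the tiling, although the tilings need not be connected by flips.

These results do not settle the flop conjecture for general reductive wall-crossings. If $\det V$ is trivial but $V$ is not quasi-symmetric, we place all proper quotients inside $\mathcal W$, but we do not prove that they are derived equivalent. We also work only in characteristic zero.

### 1.2. Related work

Reducing weights by Koszul complexes and Borel–Weil–Bott is the method of Špenko and Van den Bergh [ŠV1, ŠV2], who constructed noncommutative resolutions and semiorthogonal decompositions with it. Ordering the components by a norm on cocharacters appears in the work of Bu, Pădurariu and Toda on quasi-symmetric stacks [BPT].

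Our additional step is to construct two Koszul objects for each weight outside $\Pi$, one on either side of the window. Separatedness forces one of them to vanish on $U$. The valuative test that shows this is the one underlying S-completeness in [AHH].

For quasi-symmetric $V$, the category $\mathcal W$ is the magic window of Halpern-Leistner and Sam [HS]. They proved Theorem C(2) for generic GIT quotients, and Halpern-Leistner [HL2] obtained global versions. The extension to arbitrary proper open substacks is the new content of Theorems C(2) and D. Its last step is Bridgeland's observation that Calabi–Yau categories have no nontrivial semiorthogonal decompositions [Bri]. Windows beyond the quasi-symmetric case are studied in [HK, EHKR].

For tori, Hanlon, Hicks and Lazarev [HHL] resolved the diagonal by line bundles. Ballard et al. [B+] assembled the GIT quotients into a Cox category satisfying King's conjecture; see also [FSS]. Theorems A and B give analogues for every connected reductive group. Our window differs from the Cox category in general: for the Atiyah flop and generic $\delta$ it has two generators instead of three. Unlike [HHL], we do not claim that the length of $\mathcal P_\bullet$ equals the dimension.

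That any given GIT quotient embeds in some sufficiently large window already follows from [HL1, ŠV2]. The point here is the explicit polytope, which serves for all separated quotients at once.

### 1.3. Conventions and notation

**Categories.** The field $k$ is algebraically closed of characteristic zero. Functors are derived unless stated otherwise. We write $D^b$ for the bounded derived category of coherent sheaves, which consists of perfect complexes on our smooth stacks. In a decomposition $\langle\mathcal A,\mathcal B\rangle$ we have $\operatorname{RHom}(\mathcal B,\mathcal A)=0$.

**Groups.** Fix a maximal torus and opposite Borel subgroups $B^-$ and $B^+$, with negative and positive roots respectively. A rational $W$-invariant inner product identifies $M_{\mathbb R}$ with the space of real cocharacters. For $\lambda\in M_{\mathbb R}$, the subspace $V^{\lambda\ge0}$ is the sum of the weight spaces with $\langle\lambda,\beta_i\rangle\ge0$, and $V^{\lambda\le0}$, $V^{\lambda=0}$ and so on are defined likewise. We put $\beta_I=\sum_{i\in I}\beta_i$.

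**Stability.** A point $v$ is $\theta$-semistable if $\langle\lambda,\theta\rangle\ge0$ whenever $\lim_{t\to0}\lambda(t)v$ exists.

## 2. The window of a representation

This section constructs a family of semiorthogonal decompositions of $D^b([V/G])$, all with $\mathcal W$ in the middle.

### 2.1. Distance to the zonotope

The polytope $\Pi$ is $W$-invariant. For $\xi\in M_{\mathbb R}$, let $p(\xi)$ be the nearest point of $\Pi$, and put $f(\xi)=|\xi-p(\xi)|$. The function $f$ is $W$-invariant, and $p(\xi)$ maximizes $\langle\xi-p(\xi),-\rangle$ on $\Pi$. For a dominant weight $\chi$, put
$$
\lambda_\chi=\chi+\rho-p(\chi+\rho).
$$
Thus $\lambda_\chi=0$ exactly when $\chi\in\mathcal L$.

**Lemma 2.1.** *Let $\chi\notin\mathcal L$ be dominant, and put $\xi=\chi+\rho$ and $\lambda=\lambda_\chi$.*

1. *The vector $\lambda$ is dominant.*
2. *For nonempty sets $I\subset\{i:\langle\lambda,\beta_i\rangle>0\}$ and $J\subset\{i:\langle\lambda,\beta_i\rangle<0\}$, we have $f(\xi-\beta_I)<f(\xi)$ and $f(\xi+\beta_J)<f(\xi)$.*
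3. *If $\mu$ is dominant, $|\lambda_\mu|\le|\lambda|$ and $\lambda_\mu\ne\lambda$, then $\langle\lambda,\mu\rangle<\langle\lambda,\chi\rangle$.*

*Proof.* (1) The map $p$ is $W$-equivariant and does not increase distances. Hence $\langle\xi-s_\alpha\xi,\lambda-s_\alpha\lambda\rangle\ge0$ for each simple root $\alpha$. Since $\langle\xi,\alpha^\vee\rangle>0$, this gives $\langle\lambda,\alpha^\vee\rangle\ge0$.

(2) Write $p(\xi)=\delta+\sum_\ell p_\ell$ with $p_\ell\in[-\frac12,\frac12]b_\ell$. For $\ell\not\subset\lambda^\perp$, the point $p_\ell$ is the endpoint at which $\lambda$ is largest. The weights indexed by $I$ that lie on $\ell$ add up to a vector of length at most $|b_\ell|$, pointing in the $\lambda$-positive direction. Therefore $q=p(\xi)-\beta_I$ lies in $\Pi$.

As $\xi-\beta_I=q+\lambda$, we get $f(\xi-\beta_I)\le|\lambda|$. Equality would make $q$ the nearest point, so that $q$ would maximize $\lambda$ on $\Pi$. This is impossible because $\langle\lambda,\beta_I\rangle>0$. The same argument applies with $-\beta_J$ in place of $\beta_I$, since $|b_\ell|$ bounds the sums on both rays.

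(3) We have $\langle\lambda,p(\mu+\rho)\rangle\le\langle\lambda,p(\xi)\rangle$, and $\langle\lambda,\lambda_\mu\rangle<|\lambda|^2$ by Cauchy–Schwarz. Add the two inequalities. ∎

Only finitely many dominant weights lie within a given distance of $\Pi$. List the positive values of $|\lambda_\chi|$ as $r_1<r_2<\cdots$, and put $r_0=0$. Let $\mathcal C_m$ be the thick subcategory generated by the $\mathcal V_\chi$ with $|\lambda_\chi|\le r_m$. Then $\mathcal C_0=\mathcal W$.

The union of the $\mathcal C_m$ is $D^b([V/G])$. Indeed, every equivariant coherent sheaf has a finite resolution by equivariant vector bundles, and each of these is a summand of a finite sum of the $\mathcal V_\chi$.

### 2.2. Two Koszul objects

For dominant $\lambda$, the subspace $V^{\lambda\le0}$ is $B^-$-stable and $V^{\lambda\ge0}$ is $B^+$-stable. We therefore have proper maps
$$
\pi^-\colon[V^{\lambda\le0}/B^-]\to[V/G],\qquad \pi^+\colon[V^{\lambda\ge0}/B^+]\to[V/G],
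$$
with closed images $S_\lambda^-=G\cdot V^{\lambda\le0}$ and $S_\lambda^+=G\cdot V^{\lambda\ge0}$. For dominant $\chi\notin\mathcal L$, take $\lambda=\lambda_\chi$ and define
$$
K^-_\chi=\pi^-_*\mathcal O(\chi),\qquad K^+_\chi=\bigl(\pi^+_*\mathcal O(-\chi)\bigr)^\vee .
$$
The complex $K_\chi^\pm$ is supported on $S_\lambda^\pm$.

**Lemma 2.2.** *Suppose that $|\lambda_\chi|=r_m$ with $m\ge1$.*

1. *There are maps $\mathcal V_\chi\to K_\chi^-$ and $K_\chi^+\to\mathcal V_\chi$ whose cones lie in $\mathcal C_{m-1}$.*
2. *If $\mu$ is dominant, $|\lambda_\mu|\le r_m$ and $\lambda_\mu\ne\lambda_\chi$, then*
$$
\operatorname{RHom}(\mathcal V_\mu,K_\chi^-)=0=\operatorname{RHom}(K_\chi^+,\mathcal V_\mu).
$$

*Proof.* Put $\lambda=\lambda_\chi$.

(1) On $[V/B^-]$, the Koszul resolution of $\mathcal O_{V^{\lambda\le0}}(\chi)$ is filtered by shifts of the line bundles $\mathcal O(\chi-\beta_I)$, for $I\subset\{i:\langle\lambda,\beta_i\rangle>0\}$. Push forward to $[V/G]$. The term $I=\varnothing$ gives the map $\mathcal V_\chi\to K^-_\chi$.

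By Borel–Weil–Bott, every other term is zero or a shift of $\mathcal V_\mu$, where $\mu+\rho$ is $W$-conjugate to $\chi+\rho-\beta_I$. These terms lie in $\mathcal C_{m-1}$ by Lemma 2.1(2).

For $K^+_\chi$, the Koszul resolution on $[V/B^+]$ involves the weights $-(\chi+\beta_J)$, for $J\subset\{i:\langle\lambda,\beta_i\rangle<0\}$. After pushing forward and dualizing, the terms are zero or shifts of $\mathcal V_\mu$ with $\mu+\rho$ conjugate to $\chi+\rho+\beta_J$. We conclude in the same way.

(2) Let $\mathfrak n^\pm$ be the nilradical of the Lie algebra of $B^\pm$. The first complex is the $B^-$-cohomology of
$$
N=V_\mu^\vee\otimes\chi\otimes k[V^{\lambda\le0}],
$$
so it is computed by the weight-zero part of $\bigwedge^\bullet(\mathfrak n^-)^\vee\otimes N$. The weights of $(\mathfrak n^-)^\vee$ and of $k[V^{\lambda\le0}]$ pair nonnegatively with $\lambda$. The weights of $V_\mu^\vee\otimes\chi$ pair with $\lambda$ to at least $\langle\lambda,\chi-\mu\rangle$, which is positive by Lemma 2.1(3). Hence the weight-zero part vanishes.

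The second complex is the $B^+$-cohomology of $V_\mu\otimes(-\chi)\otimes k[V^{\lambda\ge0}]$. Here all the corresponding weights pair negatively with $\lambda$, so it vanishes as well. ∎

### 2.3. Semiorthogonal decompositions

Let $\mathcal S=\{\lambda_\chi:\chi\notin\mathcal L\}$. For $\lambda\in\mathcal S$, let $\mathcal K_\lambda^\pm$ be the thick subcategory generated by the $K_\chi^\pm$ with $\lambda_\chi=\lambda$.

**Proposition 2.3.** *For every partition $\mathcal S=\mathcal S^-\sqcup\mathcal S^+$, there is a semiorthogonal decomposition*
$$
D^b([V/G])=\langle\mathcal A,\mathcal W,\mathcal B\rangle,
$$
*where $\mathcal A$ is generated by the $\mathcal K^-_\lambda$ with $\lambda\in\mathcal S^-$, and $\mathcal B$ by the $\mathcal K^+_\lambda$ with $\lambda\in\mathcal S^+$.*

*Proof.* Fix $m\ge1$, and let $\lambda\neq\lambda'$ be elements of $\mathcal S$ of norm $r_m$. By Lemma 2.2(1), both $\mathcal K^-_{\lambda'}$ and $\mathcal K^+_{\lambda'}$ lie in the thick subcategory generated by $\mathcal C_{m-1}$ and the $\mathcal V_\mu$ with $\lambda_\mu=\lambda'$. By Lemma 2.2(2), there are no morphisms from this subcategory to $\mathcal K^-_\lambda$, and none from $\mathcal K^+_\lambda$ to it. The same vanishing holds for $\mathcal C_{m-1}$ itself. Thus the components of
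$$
\Bigl\langle\bigoplus_{\lambda\in\mathcal S^-,\ |\lambda|=r_m}\mathcal K^-_\lambda,\ \ \mathcal C_{m-1},\ \bigoplus_{\lambda\in\mathcal S^+,\ |\lambda|=r_m}\mathcal K^+_\lambda\Bigr\rangle
$$
are semiorthogonal.

Their triangulated hull is thick, because they are thick and semiorthogonal. By Lemma 2.2(1), it is contained in $\mathcal C_m$ and contains the generators of $\mathcal C_m$. Hence it equals $\mathcal C_m$. Iterating and taking the union over $m$ gives the result. ∎

**Proposition 2.4.** *The algebra $\Lambda$ has finite global dimension, and $\operatorname{RHom}(\mathcal T,-)$ identifies $\mathcal W$ with $D^b(\operatorname{mod}\Lambda)$. If a central cocharacter acts on $V$ with positive weights, then $(\mathcal V_\chi)_{\chi\in\mathcal L}$ is a full strong exceptional collection.*

*Proof.* Since $V$ is affine and $G$ is linearly reductive, $\mathcal T$ is a projective object. Hence $\mathcal W\simeq\operatorname{Perf}(\Lambda)$.

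Let $N$ be a finitely generated right $\Lambda$-module, and let $F$ be the underived tensor product $N\otimes_\Lambda\mathcal T$. Right exactness gives $\operatorname{RHom}(\mathcal T,F)=N$. Proposition 2.3 with $\mathcal S^+=\varnothing$ provides a triangle $F'\to F\to F''$ with $F'\in\mathcal W$ and $\operatorname{RHom}(\mathcal T,F'')=0$. Thus $N\simeq\operatorname{RHom}(\mathcal T,F')$ is perfect.

The algebra $\Lambda$ is finite over $R$ and graded by polynomial degree, with $\Lambda_0=k^{\mathcal L}$. Its global dimension is the projective dimension of $\Lambda_0$, which we have just shown to be finite.

Under the last hypothesis, a morphism $\mathcal V_\chi\to\mathcal V_\mu$ of positive degree strictly increases the central weight. Ordering $\mathcal L$ by this weight gives the exceptional collection. ∎

The minimal graded bimodule resolution of $\Lambda$ has multiplicity spaces $\operatorname{Tor}^\Lambda_i(\Lambda_0,\Lambda_0)$, so it is finite with finitely generated terms. We define $\mathcal P_\bullet$ by tensoring it with $\mathcal T^\vee$ on the first factor of $[V/G]\times[V/G]$ and with $\mathcal T$ on the second. Evaluation gives a map $\mathcal P_\bullet\to\Delta_*\mathcal O$.

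## 3. Separated quotients

We now show that a separated open substack selects a partition in Proposition 2.3.

### 3.1. A dichotomy

**Lemma 3.1.** *Suppose that $G$ acts properly on a $G$-stable open subset $U\subset V$. For every nonzero dominant $\lambda$, at least one of $S^-_\lambda$ and $S_\lambda^+$ is disjoint from $U$.*

*Proof.* The two sets depend only on the signs of the numbers $\langle\lambda,\beta_i\rangle$. We may therefore replace $\lambda$ by a nonzero integral cocharacter with the same signs.

Suppose that $U$ meets both $V^{\lambda\le0}$ and $V^{\lambda\ge0}$. The images of the two intersections in $V^{\lambda=0}$ are nonempty and open, so they share a point $z$. Choose $x_-\in V^{\lambda<0}$ and $x_+\in V^{\lambda>0}$ with $z+x_\pm\in U$, and put
$$
v(t)=z+x_++\lambda(t)^{-1}x_-,\qquad\text{so that}\qquad \lambda(t)v(t)=z+\lambda(t)x_++x_- .
$$
As $t\to0$, the pair $(v(t),\lambda(t)v(t))$ converges to the point $(z+x_+,z+x_-)$ of $U\times U$. But $\lambda(t)$ has no limit in $G$. This contradicts the valuative criterion for $G\times U\to U\times U$. ∎

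### 3.2. Localization and the diagonal

**Theorem 3.2.** *The four conditions of Theorem A are equivalent.*

*Proof.* Put $\mathcal U=[U/G]$ and $\mathcal D=D^b([V/G])$.

(1)⇒(2). Let $\mathcal S^-$ consist of those $\lambda\in\mathcal S$ for which $S_\lambda^-\cap U=\varnothing$, and let $\mathcal S^+$ be its complement. By Lemma 3.1, $S^+_\lambda\cap U=\varnothing$ for $\lambda\in\mathcal S^+$. Now apply Proposition 2.3.

(2)⇒(3). Let $\mathcal N\subset\mathcal D$ be the kernel of restriction, so that $D^b(\mathcal U)=\mathcal D/\mathcal N$. Taking the quotient first by $\mathcal A$ and then by $\mathcal B$ identifies $\mathcal D/\langle\mathcal A,\mathcal B\rangle$ with $\mathcal W$. Since $\mathcal A,\mathcal B\subset\mathcal N$, the image of $\mathcal N$ is $\mathcal W\cap\mathcal N$. Hence
$$
D^b(\mathcal U)\simeq\mathcal W/(\mathcal W\cap\mathcal N).
$$

(3)⇒(4). The stack $\mathcal U$ is perfect in the sense of [BFN]. Its quasi-coherent complexes therefore form the ind-completion of $D^b(\mathcal U)$, and integral kernels are determined by their functors.

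The ind-completion of a Verdier localization has a fully faithful right adjoint. Here that adjoint is $\operatorname{RHom}_{\mathcal U}(\mathcal T,-)$, so the counit
$$
\operatorname{RHom}_{\mathcal U}(\mathcal T,E)\otimes_\Lambda\mathcal T\longrightarrow E \tag{3.1}
$$
is an isomorphism for every $E$. This is the transformation induced by $\mathcal P_\bullet\to\Delta_*\mathcal O$. That map is thus a quasi-isomorphism on $\mathcal U\times\mathcal U$.

(4)⇒(1). The diagonal of $\mathcal U$ is affine, because $G\times U\to U\times U$ is a base change of $G\times V\to V\times V$. By (4), the sheaf $\Delta_*\mathcal O_{\mathcal U}$ is coherent. Hence the diagonal is finite. ∎

**Theorem 3.3.** *Let $\mathcal U$ be a proper quotient. Restriction $\mathcal W\to D^b(\mathcal U)$ has a fully faithful $R$-linear right adjoint $\iota$, and*
$$
\mathcal W=\langle\iota D^b(\mathcal U),\ \mathcal W\cap\mathcal N\rangle,
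$$
*where $\mathcal N$ is the kernel of restriction.*

*Proof.* For $E\in D^b(\mathcal U)$, properness shows that $\operatorname{RHom}_{\mathcal U}(\mathcal T,E)$ has bounded cohomology, finitely generated over $R$. By Proposition 2.4 it defines an object $\iota E\in\mathcal W$. The functor $\iota$ is fully faithful because (3.1) is an isomorphism. The unit of the adjunction gives the decomposition. ∎

## 4. Flips and flops

In this section we compare the window with a single GIT quotient, and then with all proper quotients.

### 4.1. Linear quotients

Let $h(\lambda)=\frac12\sum_\ell|\langle\lambda,b_\ell\rangle|$ be the support function of $\nabla$. For a dominant cocharacter $\lambda$, put
$$
\eta_\lambda=\sum_{\langle\lambda,\beta_i\rangle<0}|\langle\lambda,\beta_i\rangle|-2\langle\lambda,\rho\rangle .
$$

We use the following form of the quantization theorem of Teleman and Halpern-Leistner [Tel; HL1, Theorem 3.29]. The $\theta$-unstable locus has finitely many Kempf–Ness strata. Each is labelled by a dominant integral cocharacter $\lambda$ with $\langle\lambda,\theta\rangle<0$, and is open in $G\cdot V^{\lambda\ge0}$. If a representation $E$ has all its $\lambda$-weights of absolute value less than $\eta_\lambda$, for each of these $\lambda$, then
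$$
R\Gamma([V/G],E\otimes\mathcal O)\xrightarrow{\ \sim\ }R\Gamma(X_\theta,E\otimes\mathcal O).
$$

**Lemma 4.1.** *A dominant weight $\chi$ lies in $\mathcal L$ if and only if*
$$
|\langle\lambda,\mu-\delta\rangle|\le h(\lambda)-\langle\lambda,\rho\rangle \tag{4.1}
$$
*for every weight $\mu$ of $V_\chi$ and every dominant cocharacter $\lambda$.*

*Proof.* If $\chi\in\mathcal L$, then
$$
\langle\lambda,\mu-\delta\rangle\le\langle\lambda,\chi-\delta\rangle\le h(\lambda)-\langle\lambda,\rho\rangle .
$$
Let $w_0$ be the longest element of $W$. Applying this bound to $-w_0\lambda$ and $w_0\mu$ gives the lower bound.

Conversely, (4.1) for $\mu=\chi$ gives $\langle\lambda,\chi+\rho-\delta\rangle\le h(\lambda)$ for all dominant $\lambda$. Since $\chi+\rho$ is dominant and $h$ and $\delta$ are $W$-invariant, this inequality holds for every $\lambda$. Thus $\chi+\rho\in\Pi$. ∎

**Theorem 4.2.** *Suppose that $X_\theta$ is nonempty with finite stabilizers, and let $\delta=\varepsilon\theta$ with $\varepsilon$ irrational.*

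1. *If $\theta$ is dominating, restriction $\mathcal W\to D^b(X_\theta)$ is an equivalence. Hence $D^b(\mathcal U)$ embeds fully faithfully in $D^b(X_\theta)$ for every proper quotient $\mathcal U$.*
2. *If $V$ is quasi-symmetric, restriction $\mathcal W\to D^b(\mathcal U)$ is an equivalence for every proper quotient $\mathcal U$.*

*Proof.* (1) Let $\lambda$ be a Kempf–Ness cocharacter. As $\theta$ is dominating,
$$
\eta_\lambda=2h(\lambda)-2\langle\lambda,\rho\rangle .
$$
The number $\langle\lambda,\delta\rangle$ is irrational, so (4.1) is strict. The $\lambda$-weights of $\mathcal{E}nd(\mathcal T)$ therefore have absolute value less than $\eta_\lambda$. By the quantization theorem, restriction to $X_\theta$ is fully faithful on $\mathcal W$.

Since the stabilizers are finite, $X_\theta$ is a proper quotient. Restriction is thus essentially surjective by Theorem 3.2. The embeddings come from Theorem 3.3.

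(2) The weights of $V$ sum to zero, so $X_\theta$ has trivial canonical bundle. It is smooth and proper over $\operatorname{Spec}R$. Let $\omega_R^\bullet$ be the dualizing complex of $R$. By (1) and Grothendieck duality for Deligne–Mumford stacks [Nir],
$$
\operatorname{RHom}_R\bigl(\operatorname{RHom}(F,F'),\omega_R^\bullet\bigr)\simeq\operatorname{RHom}(F',F)[\dim X_\theta]
$$
for $F,F'\in\mathcal W$. Hence the two components in Theorem 3.3 are orthogonal in both directions.

Decompose $\mathcal T=\mathcal T'\oplus\mathcal T''$ accordingly, with $\mathcal T''$ vanishing on $\mathcal U$. Being a summand of $\mathcal T$, the complex $\mathcal T''$ is a vector bundle. Since $V$ is connected and $\mathcal U$ is nonempty, $\mathcal T''=0$. Thus the thick subcategory $\iota D^b(\mathcal U)$ contains $\mathcal T$, and so equals $\mathcal W$. ∎

### 4.2. Smooth stacks

Let $R^h$ be the henselization of $R$ at the origin, and put $V^h=V\times_{\operatorname{Spec}R}\operatorname{Spec}R^h$. This scheme is regular, and every nonempty closed $G$-stable subset of it contains the origin. Let $\mathcal W^h$ be the thick subcategory of $D^b([V^h/G])$ generated by $\mathcal T$.

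**Lemma 4.3.** *Under the hypotheses of Theorem 4.2(2), restriction $\mathcal W^h\to D^b(\mathcal U)$ is an equivalence for every nonempty open substack $\mathcal U\subset[V^h/G]$ that is proper over $R^h$.*

*Proof.* The vanishing statements of Lemma 2.2 and the quantization theorem commute with the flat base change $R\to R^h$. Hence Proposition 2.3 holds on $[V^h/G]$. The proof of Proposition 2.4 shows that finitely generated modules over $\Lambda\otimes_RR^h$ are perfect. The proofs of Theorems 3.3 and 4.2 then apply unchanged, once Lemma 3.1 is known for $V^h$.

For this, we first check that the regular scheme $(V^h)^{\lambda=0}$ is irreducible. Let $C$ be a connected component. Its preimage $\widetilde C$ in $(V^h)^{\lambda\ge0}$ is closed and $B^+$-stable, so $G\cdot\widetilde C$ is closed. It contains the origin, and hence so does $C$. Thus there is only one component.

We can now choose $z$ and $x_\pm$ as before, over a field $K$, together with a lift of $z$ to $V^h$. Since $R\to R^h$ is ind-étale, this lift determines a lift of the arc $v(t)\in V(K[[t]])$. The arc $\lambda(t)v(t)$ has the same image in $\operatorname{Spec}R$, so it lifts compatibly. The valuative criterion gives the same contradiction. ∎

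**Theorem 4.4.** *Under the hypotheses of Theorem D, there is a full subcategory $\mathcal W(\mathfrak X)\subset D^b(\mathfrak X)$ such that restriction to every nonempty open substack proper over $Y$ is an equivalence.*

*Proof.* Fix an irrational number $\varepsilon$. For a map $\nu\colon B\mathbb G_m\to\mathfrak X$ over a field, let $w(\nu)$ be the weight of $\nu^*\theta$. Let $\eta(\nu)$ be minus the sum of the negative weights of the virtual representation $\nu^*\mathbb T_{\mathfrak X}$. Define $\mathcal W(\mathfrak X)$ to consist of the complexes $F$ for which all weights of $\nu^*F$ lie in
$$
\varepsilon\,w(\nu)+\left[-\tfrac12\eta(\nu),\tfrac12\eta(\nu)\right]
$$
for every $\nu$. This condition is étale local on $Y$.

Let $\mathcal U$ be a nonempty open substack proper over $Y$. Since $\mathfrak X$ is irreducible, both $\mathcal U$ and $X_\theta$ surject onto $Y$.

We first work over the henselization of $Y$ at a closed point. Let $H$ be the stabilizer of the closed point of $\mathfrak X$ above it, let $V$ be the normal space there, and put $G=H^\circ$. The Luna slice theorem for stacks [AHR] identifies the base change of $\mathfrak X$ with $[V^h/H]$.

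The line bundle $\theta$ is given here by a character of $H$, and its semistable locus is the base change of $V^{ss}(\theta)$. The points of $V^{ss}(\theta)$ with infinite stabilizer form a closed conical subset whose base change is empty. So there are none, and the hypotheses of Theorem 4.2(2) hold.

On $[V^h/G]$, the weight condition defines exactly $\mathcal W^h$, with $\delta=\varepsilon\theta$. Indeed, by quasi-symmetry, $\frac12\eta(\nu)=h(\lambda)-\langle\lambda,\rho\rangle$, where $\lambda$ is the dominant cocharacter underlying $\nu$. So $\mathcal T$ satisfies the condition by Lemma 4.1. Conversely, a complex $F$ has a finite minimal resolution with terms $H^i(F|_0)\otimes\mathcal O$. If $F$ satisfies the condition, Lemma 4.1 shows that these terms are sums of summands of $\mathcal T$.

Lemma 4.3 now shows that restriction to $\mathcal U$ is an equivalence on the cover $[V^h/G]$. Taking $H/G$-equivariant objects gives the same statement on $[V^h/H]$.

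It remains to descend. Relative morphism complexes are quasi-coherent on $Y$, so full faithfulness can be checked on the henselizations. An object of $\mathcal W^h$ is a summand of a finite complex built from $\mathcal T$. It therefore spreads out to an object satisfying the weight condition over an étale neighbourhood. Thus restriction is essentially surjective étale locally on $Y$. Both categories satisfy étale descent, so restriction is an equivalence. ∎

Applying this to $\mathcal U$ and to $X_\theta$ proves Theorem D.

## 5. Applications

We illustrate the results first for Grassmannians and then for quotients that need not be projective.

### 5.1. Derived Grassmannians

Let $N\ge N'\ge e\ge1$, and consider
$$
G=\mathrm{GL}_e,\qquad V=\operatorname{Hom}(k^e,k^N)\oplus\operatorname{Hom}(k^{N'},k^e).
$$
Then $\nabla=[-N/2,N/2]^e$. For $\theta=\det^{-1}$, a point is semistable when its first component is injective. The Kempf–Ness cocharacters are $(1,\dots,1,0,\dots,0)$, so $\theta$ is dominating.

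Let $\mathcal E=[\mathcal O^{N'}\to\mathcal O^N]$ be the tautological complex on $\operatorname{Hom}(k^{N'},k^N)$. Put $r=N-N'$ and $d=N-e$. Then
$$
X_\theta=\operatorname{Gr}(\mathcal E,d),\qquad X_{-\theta}=\operatorname{Gr}(\mathcal E^\vee[1],d-r).
$$
Theorem C embeds the derived category of the second space in that of the first, and gives an equivalence when $r=0$. These are the two categories compared by the vacuum functor in [JZ].

### 5.2. Zonotopal tilings

Let $a_1,\dots,a_n$ be nonzero vectors generating $\mathbb Z^d$. Let $G\subset\mathbb G_m^n$ be the torus whose cocharacters are the relations among them. The representation $V=k^n\oplus(k^n)^\vee$ is quasi-symmetric, and a general character has nonempty semistable locus with finite stabilizers.

By the Cayley trick [HRS], fine tilings $\tau$ of the zonotope $\sum_i[0,a_i]$ correspond to triangulations of its Lawrence polytope. Flips of tilings correspond to bistellar flips, that is, to elementary toric flops.

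Each triangulation defines a toric stack $X_\tau=[U_\tau/G]$, which is a proper quotient and a crepant resolution of $\operatorname{Spec}R$. Its coarse space is projective over $\operatorname{Spec}R$ only when $\tau$ is regular. The zero fibre $\mathfrak M_\tau\subset X_\tau$ of the moment map is the hypertoric stack of the tiling; compare [AP].

**Corollary 5.1.** *The categories $D^b(X_\tau)$ and $D^b(\mathfrak M_\tau)$ do not depend on the fine tiling $\tau$.*

*Proof.* By Theorem 4.2(2), $\mathcal T$ is a tilting bundle on every $X_\tau$, with endomorphism algebra $\Lambda$.

The moment map $X_\tau\to\mathfrak g^\vee$ factors through $\operatorname{Spec}R$. It is smooth because the stabilizers are finite, so its zero fibre $\mathfrak M_\tau$ is smooth and agrees with the derived fibre. The restriction of $\mathcal T$ is a compact generator on $\mathfrak M_\tau$. By base change, its derived endomorphism algebra is $\Lambda\otimes^L_{k[\mathfrak g^\vee]}k$, which does not involve $\tau$. ∎

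Liu [Liu] constructed a three-dimensional lattice zonotope whose fine tilings are not connected by flips. Corollary 5.1 therefore gives derived equivalent stacky crepant resolutions that cannot be joined by elementary toric flops.

## References

- [AHH] J. Alper, D. Halpern-Leistner, J. Heinloth, *Existence of moduli spaces for algebraic stacks*, Invent. Math. 234 (2023).
- [AHR] J. Alper, J. Hall, D. Rydh, *A Luna étale slice theorem for algebraic stacks*, Ann. of Math. 191 (2020).
- [AP] M. Arbo, N. Proudfoot, *Hypertoric varieties and zonotopal tilings*, IMRN (2016).
- [B+] M. Ballard, C. Berkesch, M. Brown, L. Cranton Heller, D. Erman, D. Favero, S. Ganatra, A. Hanlon, J. Huang, *King's Conjecture and the Cox category*, arXiv:2501.00130.
- [BFK] M. Ballard, D. Favero, L. Katzarkov, *Variation of geometric invariant theory quotients and derived categories*, J. Reine Angew. Math. 746 (2019).
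- [BFN] D. Ben-Zvi, J. Francis, D. Nadler, *Integral transforms and Drinfeld centers in derived algebraic geometry*, J. Amer. Math. Soc. 23 (2010).
- [BO] A. Bondal, D. Orlov, *Semiorthogonal decomposition for algebraic varieties*, arXiv:alg-geom/9506012.
- [BPT] C. Bu, T. Pădurariu, Y. Toda, *Semiorthogonal decompositions for stacks*, arXiv:2605.25976.
- [Bri] T. Bridgeland, *Equivalences of triangulated categories and Fourier–Mukai transforms*, Bull. London Math. Soc. 31 (1999).
- [DS] W. Donovan, E. Segal, *Window shifts, flop equivalences and Grassmannian twists*, Compos. Math. 150 (2014).
- [EHKR] R. Eager, K. Hori, J. Knapp, M. Romo, *Grade restriction rule for D-brane transport in non-abelian gauged linear sigma models*, arXiv:2611.24250.
- [FSS] D. Favero, M. Sapronov, D. Stevanovich, *Comparing grade restriction windows to Cox windows*, arXiv:2611.16034.
- [HHL] A. Hanlon, J. Hicks, O. Lazarev, *Resolutions of toric subvarieties by line bundles and applications*, Forum Math. Pi 12 (2024).
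- [HK] D. Halpern-Leistner, K. Kemboi, *Full exceptional collections of vector bundles on rank-two linear GIT quotients*, arXiv:2202.12876.
- [HL1] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).
- [HL2] D. Halpern-Leistner, *Derived Θ-stratifications and the D-equivalence conjecture*, arXiv:2010.01127.
- [HRS] B. Huber, J. Rambau, F. Santos, *The Cayley trick, lifting subdivisions and the Bohne–Dress theorem on zonotopal tilings*, J. Eur. Math. Soc. 2 (2000).
- [HS] D. Halpern-Leistner, S. Sam, *Combinatorial constructions of derived equivalences*, J. Amer. Math. Soc. 33 (2020).
- [JZ] Q. Jiang, S. Zong, *Flag correspondences between derived Grassmannians: Clifford relations and flops*, arXiv:2611.38859.
- [Kap] M. Kapranov, *On the derived categories of coherent sheaves on some homogeneous spaces*, Invent. Math. 92 (1988).
- [Kaw] Y. Kawamata, *D-equivalence and K-equivalence*, J. Differential Geom. 61 (2002).
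- [Liu] G. Liu, *A zonotope and a product of two simplices with disconnected flip graphs*, Discrete Comput. Geom. 59 (2018).
- [Nir] F. Nironi, *Grothendieck duality for Deligne–Mumford stacks*, arXiv:0811.1955.
- [ŠV1] Š. Špenko, M. Van den Bergh, *Non-commutative resolutions of quotient singularities for reductive groups*, Invent. Math. 210 (2017).
- [ŠV2] Š. Špenko, M. Van den Bergh, *Semi-orthogonal decompositions of GIT quotient stacks*, Selecta Math. 27 (2021).
- [Tel] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).
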